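\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\begin{document}

\title{On the four-term relations for graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The four-term relations for chord diagrams can be expressed through interlacement graphs, and in that form they make sense for all graphs. Lando [J. Combin. Theory Ser. B 80 (2000) 104--121] introduced the resulting algebra of graphs. We prove his conjecture that it is spanned by interlacement graphs, and we determine the algebra in every degree. Over $\mathbb{Q}$ it is spanned by outerplanar graphs, and it is a polynomial algebra with $\lfloor 5n/2\rfloor-10$ generators in each degree $n\geq6$. Every graph invariant that satisfies the relations is built from three polynomials. Two are labeled interlace polynomials, and the third comes from spin representations. We also prove the corresponding spanning theorem and dimension formula for looped graphs.

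\bigskip

Mathematics Subject Classification. 05C31, 05C50, 57K16
\end{abstract}

\section{Introduction}

We begin with some conventions. Graphs are finite, and simple unless loops are mentioned. A \emph{looped graph} is a pair $(G,M)$, where $M\subseteq V(G)$ is the set of vertices carrying loops. The nullity of its adjacency matrix over $GF(2)$ is denoted $\nu(G,M)$. A \emph{chord diagram} is a cyclic word in which each letter occurs twice, such as the list of vertices along an Euler circuit of a 4-regular graph. Its \emph{interlacement graph} has the letters as vertices, with $u$ and $v$ adjacent when their occurrences alternate. Graphs that arise this way are \emph{circle graphs}.

The interlace polynomials \cite{AH,ABS1,ABS2} were found by rewriting invariants of Euler circuits in terms of interlacement, and then applying the new formulas to all graphs. The method remains productive; see \cite{DJY} for a recent instance. Traldi \cite{Tr} assembled these polynomials into one \emph{labeled interlace polynomial}. When the labels $\phi,\chi,\psi$ do not depend on the vertex, it is
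\[
Q_{\lambda}(G;\phi,\chi,\psi;y)=\sum_{M\subseteq X\subseteq V(G)}\phi^{|V(G)-X|}\chi^{|X-M|}\psi^{|M|}y^{\nu(G[X],M)}.
\]
Circle graphs form a vanishingly small fraction of all graphs. It is therefore natural to ask which invariants of chord diagrams can be extended to all graphs with their basic relations intact, and whether the extensions are unique.

These questions have a precise form in knot theory. A \emph{weight system} is a function on chord diagrams that satisfies Vassiliev's four-term relations. By Kontsevich's theorem \cite{BN,Ko}, weight systems classify the finite type invariants of framed knots. Lando \cite{L1} transferred the relations to graphs as follows. For distinct vertices $a$ and $b$, let $G+ab$ be obtained from $G$ by toggling the adjacency of $a$ and $b$. Let $s_{ab}G$ be obtained by toggling the adjacency of $a$ and $c$ for every neighbor $c\neq a$ of $b$. The \emph{four-term relation} is
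\begin{equation}
G-(G+ab)=s_{ab}G-(s_{ab}G+ab). \label{4T}
\end{equation}
Let $\cL_{n}$ be the rational vector space spanned by the isomorphism classes of $n$-vertex graphs, modulo these relations. Disjoint union makes $\cL=\bigoplus\cL_{n}$ an algebra, in fact a Hopf algebra. Graph invariants that respect (\ref{4T}) are called \emph{4-invariants}. Evaluating a 4-invariant on interlacement graphs gives a weight system.

Many 4-invariants have been found, one at a time. They include the chromatic polynomial, the nullity formulas for the weight systems of the HOMFLY and Kauffman polynomials \cite{BG,Me,So}, and the vertex-nullity interlace polynomial (see \cite{Kod}). Two basic problems about $\cL$ are discussed in \cite{L1}, \cite[Chapter 14]{CDM} and \cite{KL}. One is to find its dimensions and describe all 4-invariants. The other is \emph{Lando's conjecture} that $\cL$ is spanned by circle graphs, or equivalently, that a 4-invariant is determined by its weight system. As far as we know, both had been settled only in small degrees, by computation \cite{Kr,So}.

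We solve both problems. Theorem \ref{main} states that $\cL$ is spanned by the outerplanar graphs, all of which are circle graphs. It also states that $\cL$ is a polynomial algebra with $g_{n}$ generators in degree $n$, where
\[
g_{1},\ldots,g_{5}=1,1,1,2,3\qquad\text{and}\qquad g_{n}=\lfloor5n/2\rfloor-10\quad(n\geq6).
\]
Thus the dimensions of $\cL_{1},\cL_{2},\ldots$ are $1,2,3,6,10,19,32,57,94,159,\ldots$. Theorem \ref{generate} states that the algebra of all 4-invariants is generated by the coefficients of $Q_{\lambda}(G;-1,y,0;y)$, $Q_{\lambda}(G;0,1,-1;y)$ and one further polynomial. Consequently the weight systems that extend to graphs are precisely those generated by the HOMFLY, Kauffman and spinor weight systems, and each has just one extension. Theorem \ref{looped} gives the spanning theorem and the dimensions for Lando's algebra of looped, or framed, graphs \cite{L2}.

The argument has three steps. In Section 2 we show that a Fourier transform turns (\ref{4T}) into a two-term relation, so that $\dim\cL_{n}$ counts equivalence classes of graphs. The equivalence relation is familiar from the theory of groups generated by transvections. In Section 3 we bound the number of classes from above. The results of that section are essentially due to Brown and Humphries \cite{BH} and Janssen \cite{Ja}; see also \cite{Se,SSVZ}, and \cite{ACEB} for the list of trees that we use. We include proofs. In Sections 4 and 5 we obtain a matching lower bound by counting homomorphisms from outerplanar graphs to strongly regular graphs. Section 6 treats loops.

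\section{Edge slides}

For graphs $G$ and $B$ on the same vertex set $V$, put $\varepsilon(G,B)=(-1)^{|E(G)\cap E(B)|}$. These are the characters of the group of graphs on $V$ under symmetric difference. Hence each rational function $f$ on this group has a unique expansion
\[
f(G)=\sum_{B}\widehat{f}(B)\,\varepsilon(G,B).
\]
The function $f$ is invariant under isomorphism if and only if $\widehat{f}$ is.

\begin{definition}
An \emph{edge slide} is an operation $B\mapsto s_{ab}B$ in which $ab$ is an edge of $B$. Two graphs are \emph{slide equivalent} if they are related by edge slides and isomorphisms. The number of classes of connected $n$-vertex graphs is denoted $\kappa_{n}$.
\end{definition}

An edge slide is its own inverse. It preserves the vertex sets of the connected components, because each toggled pair $ac$ is joined by the unchanged path $a,b,c$.

\begin{theorem}
\label{fourier}A graph invariant $f$ is a 4-invariant if and only if $\widehat{f}$ is constant on slide equivalence classes.
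\end{theorem}

\begin{proof}
Toggling $ab$ changes the sign of $\varepsilon(G,B)$ exactly when $ab\in E(B)$. So
\[
f(G)-f(G+ab)=2\sum_{B:\,ab\in E(B)}\widehat{f}(B)\,\varepsilon(G,B).
\]
Next, $\varepsilon(s_{ab}G,B)=\varepsilon(G,s_{ba}B)$. Indeed, each side differs from $\varepsilon(G,B)$ by one sign for every $c\notin\{a,b\}$ with $bc\in E(G)$ and $ac\in E(B)$. Therefore
\[
f(s_{ab}G)-f(s_{ab}G+ab)=2\sum_{B:\,ab\in E(B)}\widehat{f}(s_{ba}B)\,\varepsilon(G,B).
\]
The two expressions agree for every $G$ if and only if their coefficients agree.
\end{proof}

The following combinations of graphs detect the connected classes. They also occur in Karev's description of the primitive elements of Lando's algebras \cite{Ka}.

\begin{definition}
For a graph $F$ let
\[
[F]=2^{-|E(F)|}\sum_{F^{\prime}}(-1)^{|E(F^{\prime})|}F^{\prime},
\]
where $F^{\prime}$ ranges over the spanning subgraphs of $F$. Let $\cP_{n}\subseteq\cL_{n}$ be spanned by the $[F]$ with $F$ a connected $n$-vertex graph.
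\end{definition}

The value of $\varepsilon(\,\cdot\,,B)$ on $[F]$ is 1 if $E(F)\subseteq E(B)$, and 0 otherwise. Hence
\begin{equation}
f([F])=\sum_{B\supseteq F}\widehat{f}(B). \label{bracket}
\end{equation}

\begin{corollary}
\label{reduce}The spaces $\cP_{n}$ generate the algebra $\cL$, and $\dim\cP_{n}\leq\kappa_{n}$. Moreover
\[
\sum_{n\geq0}(\dim\cL_{n})t^{n}=\prod_{n\geq1}(1-t^{n})^{-\kappa_{n}}.
\]
\end{corollary}

\begin{proof}
The elements $[F]$ span $\cL$, by induction on the number of edges. Each is the product of the elements associated with the components of $F$, so the $\cP_{n}$ generate. Every linear functional on $\cP_{n}$ is the restriction of a 4-invariant $f$. By (\ref{bracket}), this restriction depends only on the $\kappa_{n}$ values of $\widehat{f}$ on connected classes. Finally, $\dim\cL_{n}$ is the number of all classes of $n$-vertex graphs, and such a class is a multiset of connected classes.
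\end{proof}

\section{Brooms and spiders}

Regard the vertices of a graph $B$ as a basis of a vector space over $GF(2)$. The adjacency matrix defines an alternating form $\ip{\,}{\,}$. There is a unique quadratic form $q$ that equals 1 on each vertex and satisfies
\[
q(x+x^{\prime})=q(x)+q(x^{\prime})+\ip{x}{x^{\prime}}.
\]
If $q(u)=1$ then the transvection $T_{u}(x)=x+\ip{x}{u}u$ preserves $q$. The edge slide $s_{ab}$ replaces the basis vector $a$ by $T_{b}(a)=a+b$. We may therefore keep the space and its two forms fixed, and regard slides as changes of basis.

For a set $C$ of vertices, let $\Gamma(C)$ be the group generated by the $T_{a}$ with $a\in C$. We use the following facts repeatedly.

\begin{enumerate}
\item A vertex $v\notin C$ can be replaced, through slides, by any element of its $\Gamma(C)$-orbit.

\item Slides within $C$ do not change $\Gamma(C)$, since $T_{a+b}=T_{b}T_{a}T_{b}$ for adjacent $a,b$.

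\item If $C$ induces a connected graph then it lies in a single $\Gamma(C)$-orbit, since $T_{a}T_{b}(a)=b$ for adjacent $a,b$. Slides within $C$ stay in this orbit.
\end{enumerate}

In this paper \emph{twins} are nonadjacent vertices with the same neighbors.

\begin{lemma}
\label{twin}Let $p,p^{\prime}$ be twins in a connected graph $B$. Suppose $B-p^{\prime}$ is slide equivalent to $B_{0}$, and let $e$ be any vertex of $B_{0}$. Then $B$ is slide equivalent to the graph obtained from $B_{0}$ by adding a twin of $e$.
\end{lemma}

\begin{proof}
The vector $r=p+p^{\prime}$ is orthogonal to the whole space, and $B-p^{\prime}$ is connected. Perform the slides that turn $B-p^{\prime}$ into $B_{0}$. Some element of $\Gamma(V(B_{0}))$ takes $p$ to $e$. It takes $p^{\prime}$ to $e+r$, which is a twin of $e$.
\end{proof}

A \emph{spider} is a tree consisting of a center $o$ and paths, called \emph{legs}, that start at $o$. We need two kinds.

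\begin{definition}
For $j,m\geq1$, the \emph{broom} $D(j,m)$ has $j$ legs of length 1 and one further leg of length $m$. The \emph{$E$-spider} $E(j,k,l)$ has $j\geq1$ legs of length 1, $k$ legs of length 2, and one leg of length $l$. Here either $l=0$ and $k\geq2$, or $l\in\{3,4\}$ and $k\geq1$. In both cases the leaves on the first $j$ legs are called \emph{short}.
\end{definition}

The tree $E(1,2,0)$ is the Dynkin diagram $E_{6}$, and it is an induced subgraph of every $E$-spider.

\begin{lemma}
\label{orbit}Suppose $C$ induces a connected graph with an induced $E_{6}$, and let $U$ be the span of $C$. Let $x,x^{\prime}$ be vectors with $x+x^{\prime}\in U$ and $q(x)=q(x^{\prime})$, neither of which is orthogonal to $U$. Then $x$ and $x^{\prime}$ lie in the same $\Gamma(C)$-orbit.
\end{lemma}

\begin{proof}
Call $u\in U$ a \emph{root} if $q(u)=1$ and $u\notin U^{\perp}$. We first prove the lemma on the assumption that every root is in the orbit of $C$. Then $\Gamma(C)$ contains $T_{u}$ for every root $u$.

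We may suppose that $x$ and $x^{\prime}$ induce different functionals on $U$. If they do not, replace $x$ by $T_{a}(x)$ for some $a\in C$ with $\ip{x}{a}=1$. Now the conditions
\[
\ip{w}{x}=1,\qquad\ip{w}{x^{\prime}}=1+\ip{x}{x^{\prime}}
\]
define a coset of a subspace of codimension 2 in $U$. The form has rank at least 6 on $U$, so this subspace contains vectors $e,e^{\prime}$ with $\ip{e}{e^{\prime}}=1$. The sum of $q$ over any coset of their span is 1. Hence at least $|U|/16$ solutions $w$ have $q(w)=1$. At most $|U|/32$ vectors $w\in U$ have $w\in U^{\perp}$ or $w+x+x^{\prime}\in U^{\perp}$. Choose a solution with $q(w)=1$ that has neither property. Then $w$ and $w^{\prime}=w+x+x^{\prime}$ are roots, and $T_{w^{\prime}}T_{w}(x)=x^{\prime}$.

We verify the assumption by induction on $|C|$. If $C=E_{6}$ then $U$ is the $E_{6}$ root lattice modulo 2, and $\Gamma(C)$ acts as the Weyl group. The 36 pairs of roots of the lattice are distinct modulo 2 and form one orbit. They account for every vector with $q=1$, because a nondegenerate quadratic form on $GF(2)^{6}$ has 28 or 36 such vectors.

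Otherwise let $v\in C$ be as far as possible from the induced $E_{6}$, so that $C-v$ is connected. Let $U^{\prime}$ be its span. A root $u$ that is not orthogonal to $U^{\prime}$ is in the orbit of $v$ or of a vertex of $C-v$, by the lemma for $C-v$. If a root $u$ is orthogonal to $U^{\prime}$, then $T_{v}(u)=u+v$ is a root that is not.
\end{proof}

\begin{theorem}
\label{normal}Every connected graph $B$ with $n\geq3$ vertices is slide equivalent to a broom or an $E$-spider. If $B$ has an induced $E_{6}$, it is slide equivalent to an $E$-spider.
\end{theorem}

\begin{proof}
We use induction on $n$. The path and the triangle on three vertices are slide equivalent, and there is nothing to prove if $B=E_{6}$. In all other cases choose $v$ so that $C=B-v$ is connected, and has an induced $E_{6}$ if $B$ does. After slides within $C$ we may assume that $C$ is a broom or an $E$-spider, and that it is an $E$-spider if the original graph had an induced $E_{6}$.

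Let $U$ be the span of $C$, and let $\lambda\neq0$ be the functional that $v$ induces on $U$. If $\lambda$ has the same value on two short leaves, they are twins in $B$. Delete one of them, apply the inductive hypothesis, and use Lemma \ref{twin} to restore it as the twin of a short leaf. We may thus assume that either $j=1$, with short leaf $p$, or $j=2$, with short leaves $p,p^{\prime}$ and $\lambda(p+p^{\prime})=1$. Let $c_{1},c_{2},\ldots$ be the vertices of a longest remaining leg, in order from $o$.

Case 1. Suppose $C=D(j,m)$. Denote the path $p,o,c_{1},\ldots,c_{m}$ by $a_{1},\ldots,a_{m+2}$, and write $\lambda(a_{i})=\xi_{i-1}+\xi_{i}$ with $\xi_{0},\ldots,\xi_{m+2}\in GF(2)$. Replacing $v$ by $T_{a_{i}}(v)$ interchanges $\xi_{i-1}$ and $\xi_{i}$. If $j=1$, we sort the $\xi_{i}$, and then $v$ has exactly one neighbor. If $j=2$ we have another operation: when $\xi_{0}=\xi_{1}$, applying $T_{p^{\prime}}$ toggles both. We can then arrange that $\xi_{i}=0$ for all $i\geq1$, so that the only neighbor of $v$ is $p$ or $p^{\prime}$.

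In either event $B$ becomes a path, or a spider with three legs, one of length 1. Such a graph is a broom or has an induced $E_{6}$. The latter possibility is covered by the remaining cases, which prove the second assertion without using Case 1.

From now on $C=E(j,k,l)$. For $c\in C$, let $c^{\ast}$ be the corresponding coordinate functional on $U$. If some $x\in v+U$ has $q(x)=1$ and induces $c^{\ast}$, then by Lemma \ref{orbit} we can make $v$ a leaf attached at $c$. The functionals induced by elements of $v+U$ are those that agree with $\lambda$ on the radical $U\cap U^{\perp}$. A tree with a perfect matching has a nonsingular adjacency matrix. It follows that the radical is spanned by $p+p^{\prime}$ (if $j=2$) and $\rho=p+c_{1}+c_{3}$ (if $l=3$).

Case 2. Suppose $j=2$. One of $p^{\ast},p^{\prime\ast}$ agrees with $\lambda$ on the radical, and so is induced by some $x\in v+U$. Adding $p+p^{\prime}$ to $x$ changes $q(x)$ and does not change the functional. Hence $v$ can be attached at a short leaf, which gives $E(1,k+1,l)$.

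Together with the remark about twins, this shows that $B$ is equivalent to an $E$-spider whenever some $B-u$ is equivalent to an $E$-spider with at least two short leaves. By Lemma \ref{twin}, we are therefore done whenever
\begin{equation}
\text{some }B-u\text{ is an }E\text{-spider with a twin of one vertex added.} \label{star}
\end{equation}

Case 3. Suppose $j=1$ and $l=3$. If $\lambda(\rho)=0$ then some $x\in v+U$ induces $o^{\ast}$. Adding $\rho$ changes $q(x)$, so we obtain $E(2,k,3)$. If $\lambda(\rho)=1$ then some $x\in v+U$ induces $c_{3}^{\ast}$. When $q(x)=1$ we obtain $E(1,k,4)$. When $q(x)=0$, the vector $x+c_{2}$ has $q=1$ and induces $c_{1}^{\ast}$. After $v$ is attached at $c_{1}$, (\ref{star}) holds with $u=c_{3}$.

Case 4. Suppose $j=1$ and $l\in\{0,4\}$. The radical is zero, so some $r\in v+U$ is orthogonal to $U$. If $q(r)=0$ then $r+p$ has $q=1$ and induces $o^{\ast}$, which gives $E(2,k,l)$. If $q(r)=1$ then $r+p+c_{1}$ has $q=1$ and induces $c_{2}^{\ast}$. Attach $v$ at $c_{2}$. For $l=0$ the result is $E(1,k-1,3)$. For $l=4$, (\ref{star}) holds with $u=c_{4}$.
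\end{proof}

\begin{corollary}
\label{upper}$\kappa_{n}\leq g_{n}$ for every $n$.
\end{corollary}

\begin{proof}
This is clear for $n\leq2$. For $n\geq3$ there are $n-2$ brooms with $n$ vertices. There is no $E$-spider for $n\leq5$. For $n\geq6$ the numbers of $E$-spiders with $l=0,3,4$ are $\lfloor n/2\rfloor-2$, $\lfloor(n-5)/2\rfloor$ and $\lfloor n/2\rfloor-3$, respectively. The total is $g_{n}$.
\end{proof}

\section{Three graph polynomials}

Theorem \ref{fourier} suggests a way to construct 4-invariants.

\begin{definition}
A \emph{model} is a finite set $\Omega$ of vectors in a $GF(2)$-space with an alternating form, such that $z+z^{\prime}\in\Omega$ whenever $z,z^{\prime}\in\Omega$ and $\ip{z}{z^{\prime}}=1$. We regard $\Omega$ as a graph, with $z$ adjacent to $z^{\prime}$ when $\ip{z}{z^{\prime}}=1$. Put
\[
w_{\Omega}(G)=\sum_{z:V(G)\rightarrow\Omega}\ \prod_{uv\in E(G)}(-1)^{\ip{z_{u}}{z_{v}}}.
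\]
\end{definition}

\begin{proposition}
\label{model}$w_{\Omega}$ is a 4-invariant, and $w_{\Omega}([F])$ is the number $\hom(F,\Omega)$ of graph homomorphisms from $F$ to $\Omega$.
\end{proposition}

\begin{proof}
$\widehat{w}_{\Omega}(B)$ counts the maps $z$ for which $(\ip{z_{u}}{z_{v}})$ is the adjacency matrix of $B$. If $ab\in E(B)$, replacing $z_{a}$ by $z_{a}+z_{b}$ is a bijection from these maps to those counted for $s_{ab}B$. Now apply Theorem \ref{fourier} and (\ref{bracket}).
\end{proof}

When $\Omega$ is a triangle, this is essentially the 3-coloring invariant of Fomichev and Karev \cite{FK}. We use three infinite families of models, which are the classical examples of cotriangular spaces \cite{Ha}. Write elements of $GF(2)^{2r}$ as pairs $z=(\xi,\eta)$, let $q_{0}(z)=\xi\cdot\eta$, and use the alternating form associated with $q_{0}$.

\begin{enumerate}
\item For $y=2^{r}\geq4$, $\Omega$ consists of the nonzero vectors of $GF(2)^{2r}$.

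\item For $y=2^{r}\geq8$, $\Omega$ consists of the vectors of $GF(2)^{2r}$ with $q_{0}(z)=1$.

\item For an integer $y\geq5$, $\Omega$ consists of the vectors of weight 2 in the even-weight subspace of $GF(2)^{y}$, with the dot product.
\end{enumerate}

\begin{definition}
Let $\mathsf{H}(G;y)=Q_{\lambda}(G;-1,y,0;y)$ and $\mathsf{K}(G;y)=Q_{\lambda}(G;0,1,-1;y)$. The \emph{spinor polynomial} $\mathsf{S}(G;y)$ is the coefficient of $\prod_{v}x_{v}^{2}$ in the power series
\[
\Big(\sum_{X\subseteq V(G)}(-1)^{|E(G[X])|}\prod_{v\in X}x_{v}\Big)^{y}.
\]
\end{definition}

The binomial theorem shows that $\mathsf{S}(G;y)$ is a polynomial in $y$.

\begin{proposition}
\label{polys}If $G$ has $n$ vertices, then in families 1, 2 and 3 the value $w_{\Omega}(G)$ is $\mathsf{H}(G;y)$, $(y/2)^{n}\mathsf{K}(G;y)$ and $\mathsf{S}(G;y)$, respectively. In particular the coefficients of these polynomials are 4-invariants.
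\end{proposition}

\begin{proof}
For any looped graph $(G,M)$ and $y=2^{r}$,
\[
\sum_{z:V(G)\rightarrow GF(2)^{2r}}\ \prod_{uv\in E(G)}(-1)^{\ip{z_{u}}{z_{v}}}\prod_{v\in M}(-1)^{q_{0}(z_{v})}=y^{n+\nu(G,M)}.
\]
To see this, let $A$ be the adjacency matrix. The left side is the $r$th power of $\sum_{\xi,\eta\in GF(2)^{n}}(-1)^{\xi\cdot A\eta}=2^{n+\nu(G,M)}$.

The indicator function of $\Omega$ is $1-\delta_{0}$ in family 1, and $(1-(-1)^{q_{0}})/2$ in family 2. Expanding the product of these indicators over the vertices gives the first two formulas. In family 3 a map $z$ amounts to a list $X_{1},\ldots,X_{y}$ of vertex sets that covers each vertex exactly twice. Its sign is $\prod_{i}(-1)^{|E(G[X_{i}])|}$, which gives the third formula.
\end{proof}

On circle graphs these invariants have a standard Lie-theoretic meaning. In each family there are matrices $X_{z}$, $z\in\Omega$, with
\[
X_{z}^{2}=I\qquad\text{and}\qquad X_{z}X_{z^{\prime}}=(-1)^{\ip{z}{z^{\prime}}}X_{z^{\prime}}X_{z}.
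\]
In family 1 they are the nonidentity tensor products of Pauli matrices. In family 2 they are the skew-symmetric ones among these. In family 3 they are the products $\sqrt{-1}\gamma_{i}\gamma_{j}$ of two Clifford generators. They form orthonormal bases, for the normalized trace form, of $\mathfrak{sl}_{y}$ and $\mathfrak{so}_{y}$ in their defining representations and of $\mathfrak{so}_{y}$ in its spin representation.

The weight system of a representation \cite{BN} is obtained by assigning a basis element to each letter of a chord diagram, multiplying around the word, taking the normalized trace and summing over assignments. Here each interlaced pair contributes $(-1)^{\ip{z_{u}}{z_{v}}}$, so the result is $w_{\Omega}$ of the interlacement graph. (This sign calculation is familiar from the SYK model \cite{GJV}.) We call the three families of weight systems the \emph{HOMFLY, Kauffman} and \emph{spinor} weight systems.

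\begin{lemma}
\label{srg}Each model in the three families is regular of some degree $2h$. Two adjacent vertices have $h$ common neighbors, and two distinct nonadjacent vertices have $\mu$ common neighbors, where the values are as follows.
\[
\begin{array}{c|cccc}
\text{family} & h & \mu & \sigma=h-\mu & \pi=\mu-2h\\ \hline
1 & y^{2}/4 & y^{2}/4 & 0 & -y^{2}/4\\
2 & y(y-2)/8 & y(y-4)/8 & y/4 & -y^{2}/8\\
3 & y-2 & 4 & y-6 & 8-2y
\end{array}
\]
Hence its real adjacency matrix satisfies $A^{2}=\sigma A-\pi I+(h-\sigma)J$, where $J$ is the all-ones matrix.
\end{lemma}

\begin{proof}
In family 1 we are counting solutions of one or two independent linear equations. Family 3 consists of line graphs of complete graphs. In family 2, expand the indicator functions using $\sum_{x}(-1)^{q_{0}(x)+\ip{x}{z}}=(-1)^{q_{0}(z)}y$. The degree is $(y^{2}-2y)/4$, and distinct $z,z^{\prime}\in\Omega$ have $(y^{2}-3y-(-1)^{\ip{z}{z^{\prime}}}y)/8$ common neighbors.
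\end{proof}

\section{Outerplanar graphs}

The following fact is due to Wessel and P\"{o}schel \cite{WP}.

\begin{lemma}
\label{circle}Every outerplanar graph is a circle graph.
\end{lemma}

\begin{proof}
We may regard the graph as a spanning subgraph of a triangulated polygon. Build the polygon from a digon, by repeatedly attaching a triangle to a boundary side. We maintain a chord diagram in which each boundary side $uv$ is represented by consecutive occurrences of $u$ and $v$, with different sides represented disjointly. Begin with $uv\,uv$ or $uv\,vu$. To attach a vertex $w$ at the side $uv$, replace $uv$ by $wu\,vw$, $wu\,wv$, $uw\,vw$ or $uw\,wv$. These make $w$ adjacent to both $u$ and $v$, to $u$ only, to $v$ only, or to neither.
\end{proof}

Given integers $m_{1},\ldots,m_{k}\geq2$, construct a graph $F(m_{1},\ldots,m_{k})$ as follows. Begin with a single edge. At step $i$, join the ends of one of the most recently added edges by a new path of length $m_{i}$. The result is connected and outerplanar, and it has $2+\sum(m_{i}-1)$ vertices. We allow $k=0$.

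Let $R=\mathbb{Q}[h,\sigma,\pi]$ be the graded polynomial ring in which $h$ and $\sigma$ have degree 1 and $\pi$ has degree 2. Its degree $d$ part $R_{d}$ has dimension $\lfloor(d+2)^{2}/4\rfloor$ for $d\geq0$, and is zero for $d<0$. Direct substitution shows that
\begin{equation}
g_{n}=1+\dim R_{n-4}-\dim R_{n-9}\qquad(n\geq2). \label{gn}
\end{equation}
Elements of $R$ can be evaluated at the models of the three families, using the table in Lemma \ref{srg}. By the \emph{rank} of a subspace of $R_{d}$ we mean the dimension of the space of functions it defines on these models.

Define $a_{m}\in R_{m-1}$ by $a_{0}=0$, $a_{1}=1$ and
\begin{equation}
a_{m+2}=\sigma a_{m+1}-\pi a_{m}+(h-\sigma)(2h)^{m}. \label{rec}
\end{equation}
By Lemma \ref{srg}, the value of $a_{m}$ at $\Omega$ is the number of walks of length $m$ between any two adjacent vertices. Therefore
\begin{equation}
\hom(F(m_{1},\ldots,m_{k}),\Omega)=2h\,|\Omega|\,a_{m_{1}}\cdots a_{m_{k}}. \label{hom}
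\end{equation}

\begin{lemma}
\label{algebra}Let $P=\pi+\sigma h+h^{2}$. The subalgebra of $R$ generated by $a_{2},a_{3},\ldots$ is $\cA=\mathbb{Q}[h]\oplus PR$.
\end{lemma}

\begin{proof}
Put $\tau=h+\sigma$ and $\alpha(t)=\sum_{m\geq1}a_{m}t^{m-1}$. The recurrence (\ref{rec}) says that
\[
(1-\sigma t+\pi t^{2})\,\alpha(t)=\frac{1-\tau t}{1-2ht}.
\]
Since $1-\sigma t+\pi t^{2}=(1+ht)(1-\tau t)+Pt^{2}$, we have
\[
\frac{1}{\alpha(t)}=(1-2ht)\Big(1+ht+\frac{Pt^{2}}{1-\tau t}\Big).
\]
As $a_{2}=h$, the coefficients of $\alpha(t)$ generate the same algebra as $h$ and the elements $P\tau^{i}$, $i\geq0$. Now $h,\tau,P$ freely generate $R$. So this algebra is spanned by the powers of $h$ and the monomials in $h,\tau,P$ that are divisible by $P$.
\end{proof}

\begin{lemma}
\label{vanish}Let
\[
\Delta_{1}=\sigma,\qquad\Delta_{2}=\pi+2\sigma^{2},\qquad\Delta_{3}=4\pi+h^{2}-\sigma^{2}.
\]
Then $\Delta_{i}$ vanishes on family $i$. Conversely, a homogeneous element of $R$ that vanishes at infinitely many models of family $i$ is divisible by $\Delta_{i}$.
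\end{lemma}

\begin{proof}
The first assertion is read from the table. Modulo $\Delta_{1}$ a homogeneous element is a form in $h$ and $\pi$, and $\pi/h^{2}$ has different values at different models of family 1. Modulo $\Delta_{2}$ or $\Delta_{3}$ it is a form in $h$ and $\sigma$. The ratio $\sigma/h$ is $2/(y-2)$ in family 2 and $(y-6)/(y-2)$ in family 3. In each case a form with infinitely many of these zeros is zero.
\end{proof}

The three curves $\Delta_{i}=0$ play a role like that of the lines in Vogel's plane of Lie algebras \cite{Vo}.

\begin{proposition}
\label{rank}For $n\geq2$, the rank of $\cA_{n-2}$ is $g_{n}$.
\end{proposition}

\begin{proof}
An element of $\cA_{n-2}$ has the form $ch^{n-2}+P\Phi$ with $c\in\mathbb{Q}$ and $\Phi\in R_{n-4}$. The polynomials $P,\Delta_{1},\Delta_{2},\Delta_{3}$ are irreducible, and no two are proportional. By Lemma \ref{vanish}, the element vanishes on all three families if and only if it is divisible by $\Delta=\Delta_{1}\Delta_{2}\Delta_{3}$, which has degree 5. If so, then substituting $(h,\sigma,\pi)=(1,0,-1)$ shows that $c=0$, and hence $\Delta$ divides $\Phi$. Thus the kernel of evaluation is $P\Delta R_{n-9}$. The result follows from (\ref{gn}).
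\end{proof}

\begin{theorem}
\label{main}Modulo the four-term relations, every graph is a rational linear combination of outerplanar graphs. In particular, Lando's conjecture holds. Moreover $\cL$ is a polynomial algebra with $g_{n}$ generators in degree $n$.
\end{theorem}

\begin{proof}
For $n\geq2$ let $\mathcal{O}_{n}\subseteq\cP_{n}$ be spanned by the elements $[F(m_{1},\ldots,m_{k})]$ of degree $n$. Proposition \ref{model}, equation (\ref{hom}) and Proposition \ref{rank} show that the $w_{\Omega}$ yield $g_{n}$ independent linear functionals on $\mathcal{O}_{n}$. With Corollaries \ref{reduce} and \ref{upper} this gives
\[
g_{n}\leq\dim\mathcal{O}_{n}\leq\dim\cP_{n}\leq\kappa_{n}\leq g_{n},
\]
so equality holds throughout. Hence $\cL$ is generated by the one-vertex graph and the spaces $\mathcal{O}_{n}$. Outerplanarity is preserved by subgraphs and disjoint unions, so $\cL$ is spanned by outerplanar graphs. These are circle graphs by Lemma \ref{circle}.

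Choosing a basis of each $\cP_{n}$ presents $\cL$ as a quotient of a polynomial algebra with $g_{n}$ generators in degree $n$. By Corollary \ref{reduce} the two algebras have the same dimension in every degree, so they are isomorphic.
\end{proof}

Graph invariants are multiplied by the rule
\[
(f_{1}f_{2})(G)=\sum_{X\subseteq V(G)}f_{1}(G[X])\,f_{2}(G-X),
\]
which corresponds to the usual product of weight systems. In the next theorem, a \emph{coefficient} of a graph polynomial is the invariant that records the coefficient of $y^{i}$ on $n$-vertex graphs, and is 0 on other graphs, for some fixed $i$ and $n$.

\begin{theorem}
\label{generate}The algebra $\bigoplus\cL_{n}^{\ast}$ of 4-invariants is generated by the coefficients of $\mathsf{H}$, $\mathsf{K}$ and $\mathsf{S}$.
\end{theorem}

\begin{proof}
For each slide equivalence class $\beta$, let $f_{\beta}$ be the invariant whose transform is the indicator function of $\beta$. These form a basis. We have
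\[
\widehat{f_{1}f_{2}}(B)=\sum_{X}\widehat{f}_{1}(B[X])\,\widehat{f}_{2}(B-X),
\]
where $X$ ranges over the unions of components of $B$. So if $\beta$ has components $\beta_{1},\ldots,\beta_{k}$, then $f_{\beta_{1}}\cdots f_{\beta_{k}}$ is a positive multiple of $f_{\beta}$.

On $n$-vertex graphs, each $w_{\Omega}$ from the three families is a linear combination of coefficients, by Proposition \ref{polys}. These invariants yield $\kappa_{n}$ independent functionals on $\cP_{n}$. By (\ref{bracket}), they therefore span $\cL_{n}^{\ast}$ modulo the $f_{\beta}$ with $\beta$ disconnected. The theorem follows by induction on $n$.
\end{proof}

\begin{corollary}
A weight system of degree $n$ comes from a 4-invariant if and only if it lies in the algebra generated by the homogeneous components of the HOMFLY, Kauffman and spinor weight systems. In that case the 4-invariant is unique.
\end{corollary}

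\begin{proof}
Combine Theorems \ref{main} and \ref{generate} with the discussion after Proposition \ref{polys}.
\end{proof}

We can also measure the contribution of the two interlace polynomials. If family 3 is omitted from Proposition \ref{rank}, the rank becomes
\[
1+\dim R_{n-4}-\dim R_{n-7}=\lfloor3n/2\rfloor-4\qquad(n\geq4).
\]
This agrees with Lieberum's count for the HOMFLY and Kauffman polynomials \cite{Li}. So $\mathsf{H}$ and $\mathsf{K}$ generate all 4-invariants through degree 6, and in each degree $n\geq7$ the spinor polynomial supplies the remaining $n-6$ generators.

\section{Looped graphs}

Lando \cite{L2} extended the four-term relations to looped graphs, in connection with invariants of plane curves. For distinct vertices $a,b$ of $(G,M)$, let $M^{\prime}$ be obtained from $M$ by toggling $a$ if $b\in M$, and let $M^{\prime}=M$ otherwise. The relation is
\begin{equation}
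(G,M)-(G+ab,M)=(s_{ab}G,M^{\prime})-(s_{ab}G+ab,M^{\prime}). \label{l4T}
\end{equation}
It is usually written with a minus sign on the right when $b\in M$. Multiplying each generator by $(-1)^{|M|}$ removes this sign. Let $\widetilde{\cL}$ be the resulting algebra over $\mathbb{Q}$.

Define $\widetilde{g}_{1}=\widetilde{g}_{2}=2$, and for $n\geq3$ let
\[
\widetilde{g}_{n}=3g_{n}+g_{n-1}-1+\lfloor(n-3)^{2}/4\rfloor+\max\{0,\lfloor(n-5)/2\rfloor\}.
\]
The first six values are $2,2,3,6,11,19$, and $\widetilde{g}_{n}=\lfloor n^{2}/4\rfloor+9n-45$ for $n\geq7$.

Expand an invariant as $f(G,M)=\sum_{B}\widehat{f}(B,M)\varepsilon(G,B)$. The proof of Theorem \ref{fourier} shows that (\ref{l4T}) is equivalent to
\begin{equation}
\widehat{f}(s_{ba}B,M)=\widehat{f}(B,M^{\prime})\qquad\text{whenever }ab\in E(B). \label{lslide}
\end{equation}
In the language of Section 3, $s_{ba}$ replaces $b$ by $a+b$. The sum of the new basis vectors indexed by $M$ equals the sum of the old ones indexed by $M^{\prime}$. So (\ref{lslide}) says that $\widehat{f}$ is a function of the class of a pair $(B,x)$, where the vector $x=\sum_{v\in M}v$ is held fixed as the basis slides.

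Let $\widetilde{\kappa}_{n}$ be the number of such classes with $B$ connected on $n$ vertices. Define $[F,M]$ like $[F]$, keeping the loops in every term. Then Corollary \ref{reduce} holds for $\widetilde{\cL}$, with the same proof.

\begin{lemma}
\label{lupper}$\widetilde{\kappa}_{n}\leq\widetilde{g}_{n}$.
\end{lemma}

\begin{proof}
For $n\leq2$ there are exactly two classes, according to whether $x=0$. For $n\geq3$ we may assume that $B$ is a broom or an $E$-spider. If $p,p^{\prime},p^{\prime\prime}$ are distinct short leaves then $T_{o}T_{p^{\prime\prime}}T_{p^{\prime}}T_{o}(p)=p+p^{\prime}+p^{\prime\prime}$. Replacing $p$ by this vector does not change the graph. In this way we can reduce the number of short leaves appearing in $x$ by two, whenever that number is at least three.

Suppose $B=E(j,k,l)$. By Lemma \ref{orbit}, the vectors outside the radical give at most two classes. A vector in the radical is a sum of an even number of short leaves or, if $l=3$, the sum of $c_{1}+c_{3}$ and an odd number of short leaves. It reduces to $0$, $p+p^{\prime}$ or $p+c_{1}+c_{3}$. So there are at most three classes, plus one if $j\geq2$ and one if $l=3$.

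Suppose $B=D(j,m)$. Define a linear map $\partial$ to the even subsets of $\{0,\ldots,m+2\}$ by sending each short leaf to $\{0,1\}$, $o$ to $\{1,2\}$, and $c_{i}$ to $\{i+1,i+2\}$. Under $\partial$ the transvections of the vertices act as the adjacent transpositions. Applying $T_{a}$ to the entire basis is a sequence of slides, so $(B,x)$ and $(B,T_{a}(x))$ are in the same class. Hence we may assume $\partial x=\{0,\ldots,2i-1\}$, where $0\leq2i\leq m+3$. If $i\geq1$ then $x$ reduces to $p+c_{1}+c_{3}+\cdots+c_{2i-3}$. If $i=0$ then $x$ reduces to $0$ or $p+p^{\prime}$. This gives at most $3+\lfloor(m-1)/2\rfloor$ classes, plus one if $j\geq2$. When $m=1$ and $j\geq2$, the classes of $p+p^{\prime}$ and $p+c_{1}$ coincide.

For $n=3$ we have three classes. For $n\geq4$ there are $g_{n}$ trees to consider, and $g_{n-1}$ of them have $j\geq2$. Since $\sum_{m=1}^{n-2}\lfloor(m-1)/2\rfloor=\lfloor(n-3)^{2}/4\rfloor$, the total is at most $\widetilde{g}_{n}$.
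\end{proof}

\begin{theorem}
\label{looped}The algebra $\widetilde{\cL}$ is spanned by looped circle graphs. It is a polynomial algebra with $\widetilde{g}_{n}$ generators in degree $n$.
\end{theorem}

\begin{proof}
As in Theorem \ref{main}, it suffices to find $\widetilde{g}_{n}$ independent elements $[F,M]$ of degree $n$, where $F$ is connected and all its spanning subgraphs are circle graphs. The cases $n\leq2$ are immediate, so let $n\geq3$.

We use test graphs of levels $i=0,1,2,\ldots$, where a test graph of level $i$ has $i$ loops. At levels 0 and 1 we use the graphs $F(m_{1},\ldots,m_{k})$, with any choice of the looped vertex at level 1. For $i\geq2$, begin with a path on $2i-1$ vertices, with loops at the vertices in odd positions. Add $e\geq0$ vertices, each adjacent to just the first two looped vertices. Then build $F(m_{1},\ldots,m_{k})$ on the first edge of the path. We write $a=a_{m_{1}}\cdots a_{m_{k}}$, so that $n=2i-1+e+\deg a$.

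These graphs are outerplanar when $e\leq1$. Hence every spanning subgraph of a test graph arises from an outerplanar graph by adding isolated vertices, leaves and twins. These operations preserve circle graphs: insert $ww$ in the word, replace one occurrence of $u$ by $wuw$, or replace the two occurrences of $u$ by $wu$ and $uw$.

Next we construct invariants. Replace each model of family 1 by the isomorphic model
\[
\Omega=\{(z,1+q_{0}(z)):z\neq0\}\subseteq GF(2)^{2r}\oplus GF(2),
\]
where the last coordinate does not affect the form. In each family let $\Omega^{\prime}$ be the set of sums of two distinct nonadjacent elements of $\Omega$. Then $\{0\}$, $\Omega$ and $\Omega^{\prime}$ are pairwise disjoint. For a set $\Theta$ of vectors, let $w_{\Omega,\Theta}(G,M)$ be the sum defining $w_{\Omega}(G)$, restricted to the maps $z$ with $\sum_{v\in M}z_{v}\in\Theta$. The bijection used in Proposition \ref{model} shows that $w_{\Omega,\Theta}$ satisfies (\ref{lslide}). Its value on $[F,M]$ counts the homomorphisms $z:F\rightarrow\Omega$ with $\sum_{v\in M}z_{v}\in\Theta$.

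We now list invariants of each level $i$. They vanish on graphs with fewer than $i$ loops. The matrix of values of invariants on test graphs is therefore block triangular, and its rank is at least the sum of the ranks of its diagonal blocks. In computing these ranks, we drop positive factors that depend only on the invariant.

Levels 0 and 1. At level 0 we use the invariant that is $w_{\Omega}(G)$ when $M=\emptyset$, and 0 otherwise. At level 1 we use $w_{\Omega,\Omega}$. By Proposition \ref{rank}, each block has rank $g_{n}$.

Level 2. We use $w_{\Omega,\{0\}}$ minus the invariant of level 0, and also $w_{\Omega,\Omega^{\prime}}$. The first counts homomorphisms that identify the two looped vertices. The second counts those that send them to distinct nonadjacent vertices. So a test graph gives the pair
\[
((2h)^{e}a,\ \mu^{e}a)\in R_{n-3}\times R_{n-3},\qquad\text{where }\mu=h-\sigma.
\]
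Over all degrees these pairs span a subalgebra of $R\times R$. Its first projection is $\cA$. Its second projection contains $h,\mu$ and $P$, so it is $R$. The subalgebra contains $(2h,2h)-(2h,\mu)=(0,h+\sigma)$, and hence it contains $0\times(h+\sigma)R$. In degree $n-3$ the first projection has rank $g_{n-1}$. Since $h+\sigma$ is prime to $\Delta$, the space $(h+\sigma)R_{n-4}$ has rank $\dim R_{n-4}-\dim R_{n-9}=g_{n}-1$. The block therefore has rank at least $g_{n-1}+g_{n}-1$.

Level $i\geq3$, where $d=n+1-2i\geq0$. We use family 3 with $y\geq2i$, taking $\Theta$ to be the set of vectors of weight $2i$. The images of the looped vertices must then be $i$ disjoint pairs. For $i=3$ we also use family 1 with $\Theta=\{(0,1)\}$. This vector is not in $\{0\}\cup\Omega\cup\Omega^{\prime}$. Two elements of $\Omega$ extend to a triple with this sum if and only if they are distinct and nonadjacent.

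In both families the looped vertices have distinct, pairwise nonadjacent images, so a test graph gives the value $\mu^{e}a$. These elements span $R_{d}$. By Lemma \ref{vanish}, the block has rank $\dim R_{d}-\dim R_{d-2}=d+1$ if $i\geq4$. If $i=3$ it has rank $\dim R_{d}-\dim R_{d-3}=d+1+\lfloor d/2\rfloor$.

The numbers $d+1=n+2-2i$ sum to $\lfloor(n-3)^{2}/4\rfloor$ over the levels $i\geq3$. So the ranks of the blocks sum to at least $\widetilde{g}_{n}$, as required.
\end{proof}

\section{A closing comment}

The dimensions of $\cL_{n}$ and $\widetilde{\cL}_{n}$ are numbers of equivalence classes, and the Fourier transform requires only division by 2. The same dimensions are therefore obtained over every field of characteristic other than 2. Our spanning theorems use interpolation in characteristic 0, and we do not know whether they hold over $\mathbb{Z}$. There is also the problem of describing all weight systems that depend only on the interlacement graph, which Chmutov and Lando \cite{CL} related to mutation of knots. Theorem \ref{generate} identifies those that extend to arbitrary graphs; it does not describe the others.

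\end{document}
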